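\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{problem}{Problem $\star$}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title[Minimal graphs and a free boundary problem]{Entire minimal graphs and monotone solutions of a free boundary problem of Allen--Cahn type}
\author{Claude}
\date{Autonomous unpublished manuscript}

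\begin{document}

\begin{abstract}
Kamburov showed that every sufficiently large dilate of the Bombieri--De Giorgi--Giusti minimal graph is followed by a monotone solution of the free boundary problem associated with $\int|\nabla u|^2+1_{\{|u|<1\}}$. We extend this example to a correspondence. Let $\cC$ be a strictly stable, strictly minimizing hypercone with an isolated singularity, in any dimension. Every entire minimal graph with tangent cylinder $\cC\times\R$ at infinity is followed by a monotone solution whose free boundaries are entire smooth graphs. No dilation and no symmetry are needed. Conversely, every such solution with this tangent cylinder follows an entire minimal graph. The solutions that follow a given graph form an $N$-parameter family, where $N$ is the number of negative eigenvalues of $-\Delta-|A|^2$ on the link of $\cC$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

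Our subject is the free boundary problem
\begin{equation}\label{FBP}
\begin{aligned}
\Delta u&=0&&\text{in the interphase }\{|u|<1\},\\
|\nabla u|&=1&&\text{on }F^\pm(u):=\del\{u=\pm1\},
\end{aligned}
\end{equation}
for functions $u:\R^{n+1}\to[-1,1]$. Points are written $X=(x,y)\in\R^n\times\R$. We call a solution \emph{graphical} if it is nondecreasing in $y$ and $F^\pm(u)$ are smooth graphs over $\R^n$. Then $\del_yu>0$ in the closed interphase, and $\{u=0\}$ is an entire graph as well.

Two entire graphs are \emph{asymptotic} if, outside a compact set, one is the normal graph over the other of a function bounded by $C|x|^{-\delta}$, for some $\delta>0$. A graphical solution \emph{follows} a graph $\Gamma$ if its zero set is asymptotic to $\Gamma$.

\begin{problem}
Is every entire minimal graph followed by a graphical solution? Does every graphical solution follow an entire minimal graph? How many solutions follow the same graph?
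\end{problem}

Problem \eqref{FBP} is the Euler--Lagrange equation of
\[
I(u)=\int|\nabla u|^2+1_{\{|u|<1\}},
\]
a variant of the Allen--Cahn energy. De Giorgi conjectured that bounded monotone solutions of the Allen--Cahn equation are planar up to dimension eight, as entire minimal graphs are. Savin \cite{Savin} proved this for solutions with limits $\pm1$, and the recent preprint \cite{OAI} removes that assumption. In $\R^9$, del Pino, Kowalczyk and Wei \cite{PKW} found counterexamples near $\Gamma_\alpha=\alpha^{-1}\Gamma_1$, where $\Gamma_1$ is the minimal graph of Bombieri, De Giorgi and Giusti \cite{BdGG} and $\alpha$ is small. Further counterexamples come from the global minimizers of Liu, Wang and Wei \cite{LWW2} through a theorem of Jerison and Monneau \cite{JM}. For uniqueness of minimizers asymptotic to the Simons cone, see Lee and Sarnataro \cite{LS}.

Graphical solutions of \eqref{FBP} are planar when $n+1\le8$ \cite{SavinCDM,Val}; see \cite{CFFS} for solutions that are only stable or monotone. Kamburov \cite{K} proved that there is a non-planar graphical solution in $\R^9$. It follows $\Gamma_\alpha$, again for small $\alpha$. Liu, Wang and Wei \cite{LWW} later built solutions of \eqref{FBP} near the Simons cone and near catenoids. The constructions in \cite{K,PKW} depend on the symmetry of $\Gamma_1$, on its explicit asymptotics, and on the smallness of $\alpha$.

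We answer all three questions under a hypothesis on the blow-down alone. A \emph{regular cone} is a non-flat area-minimizing hypercone $\cC\subset\R^n$ with smooth link $\cL$. Let $\mu_1<\mu_2\le\cdots$ be the eigenvalues of $-\Delta_\cL-|A_\cL|^2$, with eigenfunctions $\varphi_1>0,\varphi_2,\dots$. Let $\gamma_j$ be the larger root of
\[
\gamma_j(\gamma_j+n-3)=\mu_j,
\]
so that $|x|^{\gamma_j}\varphi_j$ is a Jacobi field on $\cC$. Put
\[
\gamma=\gamma_1,\qquad N=\#\{j:\mu_j<0\}=\#\{j:\gamma_j<0\}.
\]
We call $\cC$ \emph{strict} if it is strictly stable and strictly minimizing in the sense of Hardt and Simon \cite{HS}; see \S\ref{sec:cone}. We say that $\bC=\cC\times\R$ is a \emph{tangent cylinder} of a graph $\Sigma$ if $\lambda_i^{-1}\Sigma\to\bC$ locally in Hausdorff distance for some sequence $\lambda_i\to\infty$. For a solution, this refers to its zero set.

\begin{theorem}\label{main}
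Let $\cC\subset\R^n$ be a strict regular cone and let $0<\eta<1$.
\begin{enumerate}
\item[(a)] Every entire minimal graph $\Gamma$ with tangent cylinder $\bC$ is followed by a graphical solution $u$ of \eqref{FBP}.
\item[(b)] Every graphical solution $u$ with tangent cylinder $\bC$ follows an entire minimal graph $\Gamma$.
\end{enumerate}
In both cases the choice can be made so that, outside a compact set, $F^\pm(u)$ are normal graphs over $\Gamma$ of functions $\pm1+O(|x|^{\eta-1})$.
\end{theorem}

To describe all solutions that follow $\Gamma$, let $S=\Gamma\cap\{y=0\}\subset\R^n$ and $J_S=\Delta_S+|A_S|^2$. For $\lambda\in\{\gamma_2,\dots,\gamma_N\}$, let $\cK_\lambda$ be the space of solutions of $J_Sw=0$ near infinity that are $O(|x|^{\lambda+\eta})$ for all $\eta>0$, modulo those that are $O(|x|^{\lambda-\delta})$ for some $\delta>0$. Its dimension is $\#\{j:\gamma_j=\lambda\}$ (Lemma \ref{slice}). If $u$ follows $\Gamma$, then near infinity $\{u(\cdot,0)=0\}$ is the normal graph over $S$ of a function $\omega_u$.

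\begin{theorem}\label{fibre}
Let $\cC$ and $\Gamma$ be as in Theorem \ref{main}, and let $u$ follow $\Gamma$.
\begin{enumerate}
\item[(a)] If $u'$ follows $\Gamma$ and is not a vertical translate of $u$, then
\begin{equation}\label{lead}
\omega_{u'}-\omega_u=w_0+O(|x|^{\lambda-\delta})
\end{equation}
for some $\delta>0$, some $\lambda\in\{\gamma_2,\dots,\gamma_N\}$ and some nonzero $w_0\in\cK_\lambda$.
\item[(b)] For every such $\lambda$ and $w_0$ there is a $u'$ that follows $\Gamma$ and satisfies \eqref{lead}.
\end{enumerate}
The same statements hold for the entire minimal graphs asymptotic to $\Gamma$. Both families are therefore parametrized by $\R\times\bigoplus_\lambda\cK_\lambda\cong\R^N$.
\end{theorem}

For the minimizing quadratic cones $N=1$. So, modulo vertical translations, each graph is followed by exactly one solution. Y.~Wang \cite{Wang} recently proved that $\Gamma_1$ is the only entire minimal graph in $\R^9$ whose tangent cylinder is the Simons cylinder, up to translation, dilation and reflection. In the setting of \cite{K} we therefore get the following.

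\begin{coro}
For every $\alpha>0$ there is exactly one graphical solution $u_\alpha$ that follows $\Gamma_\alpha$ and vanishes at the origin. Up to translation and reflection, these are all the graphical solutions in $\R^9$ whose tangent cylinder is the Simons cylinder.
\end{coro}

The theorems also apply to Simon's entire graphs \cite{Si89} over strict isoparametric cones. If the link has $g\ge3$ distinct principal curvatures, then $|A_\cL|^2=(g-1)(n-2)$. The constants and the coordinate functions then give $N\ge n+1$, and uniqueness fails.

In $\R^9$, every non-planar graphical solution or entire minimal graph has a tangent cylinder over a regular cone; see (F2) and (F4) below. There strictness is the only hypothesis, and both known minimizing cones in $\R^8$ satisfy it. We do not settle Problem $\star$ for regular cones that are not strict, of which we know no example, or for cones with singular links.

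Several of our tools come from minimal surface theory. For minimal graphs, uniqueness of the tangent cylinder and growth estimates like Proposition \ref{slope} go back to Simon \cite{Si89}. The barriers and non-concentration estimates of \S\ref{sec:super} adapt ideas of Sz\'ekelyhidi \cite{Sz} and of Edelen and Sz\'ekelyhidi \cite{ES}, whose Liouville theorem is an essential input. Parametrizing minimal hypersurfaces by Jacobi fields, as in Theorem \ref{fibre}, is an idea of \cite{CHS,Chan}. Uniform second order estimates for \eqref{FBP}, which precede Lemmas \ref{smooth} and \ref{formal}, are due to An-Lacroix \cite{An}.

\section{Outline of strategy.}

We write $\rho=|x|$, $R=|X|$ and $e=e_{n+1}$. Graphs carry the upward normal $\nu$, and $\psi=\nu\cdot e$. The sign of the mean curvature $H$ is chosen so that its linearization is $J=\Delta+|A|^2$.

\begin{definition}
A \emph{layer} over a region of $\R^n$ is a continuous function $v$ that equals $-1$ below one smooth graph and $1$ above another, and is smooth with $\del_yv>0$ in the closed set between them. It is a \emph{subsolution} if $\Delta v>0$ in that set, $|\nabla v|\ge1$ on $F^-(v)$ and $|\nabla v|\le1$ on $F^+(v)$. Reversing these three inequalities defines a \emph{supersolution}.
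\end{definition}

In Section \ref{sec:layer} we show that the zero set of a solution satisfies, up to a negligible error, an equation $\cH=0$ with $\cH=H+O(\rho^{-3})$. The two parts of Theorem \ref{main} then become the same task: to pass from a graph solving one of $H=0$, $\cH=0$ to a nearby graph solving the other.

Such a graph has two necks around the axis $\{\rho=0\}$. At height $y$ the neck has radius about $|y|^{1/(1-\gamma)}$, and $\psi$ is about $\rho^\gamma$ (Section \ref{sec:jacobi}). Barriers can only absorb displacements smaller than $\rho^\gamma$. The displacement we need is of order $\rho^{-1}$, which is larger. In \cite{K,PKW} the leading error vanishes on the Simons cone by symmetry, but in general it does not. Inverting $J$ directly does not help, because the resulting estimate deteriorates in the necks.

In Section \ref{sec:ansatz} we therefore first remove the error on the single slice $\{y=0\}$, by a horizontal diffeomorphism independent of $y$. Since the graph is almost vertical, this reduces the error enough for $J$ to be inverted. We obtain barriers outside a compact set. Section \ref{sec:exist} fills in the compact set by minimizing $I$ and sliding vertically, which is why no small parameter is needed. Section \ref{sec:unique} proves Theorem \ref{fibre}.

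\subsection*{Conventions.}
We fix $k=10n$. Estimates on a hypersurface are meant outside a compact set. An estimate containing $\eta$ holds for every $\eta>0$, and one containing $\delta$ holds for some $\delta>0$. From now on $w=O(m)$ means $\rho^j|\nabla^jw|\le C_jm$ for all $j\ge0$.

We write $w^*(X)$ for the supremum of $|w|$ on the intrinsic ball of radius $\rho/4$ about $X$. We write $\|w\|(X)$ for the supremum, on the ball of radius $\rho/8$, of $\rho^j|\nabla^jw|$ for $j$ up to a fixed large order. If $w=O(\rho)$, interpolation gives, for any choice of this order,
\begin{equation}\label{interp}
\|w\|\le\rho^\eta(w^*+\rho^{-k}).
\end{equation}
So pointwise bounds imply derivative bounds at the cost of a factor $\rho^\eta$.

\section{The transition layer and its geometry at infinity.}\label{sec:layer}

\subsection{Minimizers and the equation of the zero set.}

We use the following known facts, and their classical counterparts for minimizing boundaries \cite{Giusti}.
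\begin{itemize}
\item[(F1)] \cite{AC,CC,PV} Minimizers of $I$ are uniformly locally Lipschitz and grow linearly away from their free boundaries. Locally uniform limits of minimizers are minimizers, and the interphases converge. If $u_i$ are global minimizers and $\lambda_i\to\infty$, a subsequence of $u_i(\lambda_i\cdot)$ converges in $L^1_{\rm loc}$ to $1_E-1_{E^c}$, where $E$ minimizes perimeter. The rescaled interphases and zero sets converge to $\del E$ locally in Hausdorff distance.
\item[(F2)] \cite{SavinCDM,Val} There are $0<c_1<c_2<1$ with the following property. Let a minimizer vanish at the center of a cylinder of radius and half-height $l$, and let its zero set lie within $\theta$ of the middle plane, where $0<\theta_0\le\theta\le\eps(\theta_0)l$. Then the same holds in a rotated cylinder with $c_2l$ and $c_1\theta$ in place of $l$ and $\theta$. Global minimizers with a flat blow-down are planar.
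\item[(F3)] \cite[Theorem 1.1]{DSJ} If a minimizer of $\int|\nabla v|^2+1_{\{v>0\}}$ in a vertical cylinder is monotone in $y$ and its free boundary stays away from the top and bottom, then the free boundary is a smooth graph.
\item[(F4)] Blow-downs of classical global minimizers are cones, by Modica's inequality and the monotonicity formula \cite{AT,CFFS}. A minimizing cone $E$ with $E+te\subset E$ for all $t>0$ is a half-space or a vertical cylinder \cite{Giusti,SavinCDM}.
\end{itemize}

Let $\Sigma_t(u)=\{u=t\}$ for $|t|<1$, and $\Sigma_{\pm1}(u)=F^\pm(u)$.

\begin{lemma}\label{comp}
\begin{enumerate}
\item[(a)] Graphical solutions are global minimizers of $I$.
\item[(b)] Let $u$ minimize $I$ in a bounded cylinder $Q=D\times(-T,T)$, and let $v$ be a subsolution over $\overline D$ with $v\le u$ on $\del Q$. Then $v\le u$ in $Q$. The symmetric statement holds for supersolutions.
\item[(c)] Let $u,u'$ be graphical solutions. If $\Sigma_t(u)\cap\del B_r$ lies strictly below $\Sigma_t(u')$ for all $t\in[-1,1]$, then $\Sigma_t(u)\cap B_r$ lies weakly below $\Sigma_t(u')$ for all $t$.
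\end{enumerate}
\end{lemma}

\begin{lemma}\label{smooth}
In the situation of {\rm(F1)}, let $\tilde u_i=\lambda_i^{-1}u_i(\lambda_i\cdot)$. Near a compact subset of the regular part of $\del E$, for large $i$ the interphase is a single smooth layer, in which each derivative of $\tilde u_i$ is bounded uniformly in $i$. The zero sets converge smoothly with multiplicity one. If the $u_i$ are graphical, then $\psi$, divided by its value at a point, subconverges smoothly on connected compact sets to a positive Jacobi field.
\end{lemma}

A hypersurface \emph{has scale} $\rho$ near a point if dilation by $1/\rho$ makes it a graph over a ball of fixed radius, with all derivatives bounded independently of $\rho$. Let $z$ be the signed distance to it. Functions on the hypersurface are extended to be constant on normal lines.

\begin{lemma}\label{formal}
To each oriented hypersurface $\Sigma$ of large scale $\rho$ one can attach a function $\cH[\Sigma]$ on $\Sigma$ and a function $v_\Sigma$ on $\{|z|\le3\}$, by a local rule that commutes with rigid motions, so that the following hold.
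\begin{enumerate}
\item[(a)] $\rho^3(\cH-H)$ is a smooth function of a finite jet of the dilated surface, with bounds independent of $\rho$.
\item[(b)] $|\Delta v_\Sigma|\le C\rho^{-k}$. On $\{v_\Sigma=\pm1\}$ we have $\log|\nabla v_\Sigma|=\pm(1+o(1))\cH[\Sigma]$, up to an error $C\rho^{-k}$.
\item[(c)] $|v_\Sigma-z|\le C/\rho$. If $\Sigma'$ is the normal graph of $w$ and $\|w\|\le1$, then $|v_{\Sigma'}-v_\Sigma+w|\le C\|w\|/\rho$ for $|z|\le2$.
\item[(d)] If $\Sigma=\{u_i=0\}$ is as in Lemma \ref{smooth} and $\rho=\lambda_i$, then $\cH[\Sigma]=O(\rho^{-k})$, and $|u_i-v_\Sigma|\le C\rho^{-k}$ in the closed interphase.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{comp}]
We use the calibration given by vertical translates, as in \cite{AAC}. For a layer $v$, let $p(x,t)$ and $a(x,t)$ be the values of $\nabla v$ and $\Delta v$ at the point of $\Sigma_t(v)$ over $x$. Then $a=\operatorname{div}_xp+p\cdot\del_tp$. For any competitor $w$,
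\[
|\nabla w|^2+1_{\{|w|<1\}}\ge2p(x,w)\cdot\nabla w+(1-|p(x,w)|^2)1_{\{|w|<1\}},
\]
with equality for $w=v$. Up to a divergence and a function of $x$, the right side is
\[
-2\int_0^wa(x,t)\,dt-(1-|p(x,w)|^2)1_{\{|w|=1\}}.
\]
This vanishes if $v$ is a solution, which gives (a). If $v$ is a subsolution and $w\le v$ has the same boundary values, we get $I(w)>I(v)$ unless $w=v$. Take $w=\min(u,v)$. Since $I(w)=I(v)+I(u)-I(\max(u,v))\le I(v)$, we obtain (b).

For (c), write $\Sigma_t(u)=\{y=f(x,t)\}$. Then \eqref{FBP} becomes
\begin{equation}\label{hodo}
\iint DG(\nabla f)\cdot\nabla\phi\,dx\,dt=0,\qquad G(p,q)=\frac{1+|p|^2}{q}+q,
\end{equation}
for all $\phi$ compactly supported in $x$, with no condition at $t=\pm1$. Let $f'$ correspond to $u'$. Let $\phi=(f-f')_+$ where $(x,f)\in B_r$, and $\phi=0$ elsewhere. By hypothesis $\phi$ is Lipschitz. Subtract the two equations. Since $G$ is strictly convex for $q>0$, we get $\phi=0$.
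\end{proof}

\begin{proof}[Proof of Lemma \ref{smooth}]
Let $X_i$ lie in the closed interphase of $u_i$, with $X_i/\lambda_i$ tending to a regular point of $\del E$ with normal $\nu$. By (F1), $X_i$ is at bounded distance from a zero $Z_i$. Iterate (F2) about $Z_i$, starting from a small multiple of $\lambda_i$. The rotations are summable and $\theta_0$ is arbitrary. So any limit of $u_i(Z_i+\cdot)$ has its zero set in $\nu^\perp$, and is the planar solution with gradient $\nu$. By the flatness theorem of \cite{AC}, the free boundaries are smooth near $X_i$ and $\nabla u_i(X_i)\to\nu$. In particular there is a single layer.

Use coordinates $\xi\in\nu^\perp$, and write the level sets of $\tilde u_i$ as graphs $f(\xi,t)$ in the direction $\nu$, for $|t|\le\eps=1/\lambda_i$. Then $f$ satisfies \eqref{hodo}. In a small ball $V=\nabla f-(0,1)$ is as small as we wish, and $DG(\nabla f)=2V+Q(V)$ with $Q$ of quadratic order. Differentiate $j$ times in $\xi$, test with $\chi(\xi)^2D^j_\xi f$, and apply Moser's composition inequality to $Q(V)$ for each $t$. In $L^2$ norms averaged over $t$,
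\[
|D_\xi^jV|_{B_{s/2}}\le C_j\sup|V|\,|D_\xi^jV|_{B_s}+C_js^{-1}|D_\xi^{j-1}V|_{B_s}+C_js^{-j}|V|_{B_s}.
\]
Absorption and induction bound all these norms independently of $\eps$. The equation can also be written $\del_tV=B(V)D_\xi V$ with $B$ smooth. Hence the bounds hold for each fixed $t$, and they give pointwise bounds on all derivatives of $V$.

If $u_i$ is graphical, then $\phi=e\cdot(\nu-\nabla_\xi f)$ is a positive solution of the linearization of \eqref{hodo}. Repeated even reflection in $t$ turns this into a uniformly elliptic equation in divergence form in a fixed ball, so Harnack's inequality holds. The preceding estimates then bound all derivatives of $\phi/\phi(0)$. The $t$-component of $D^2G\,\nabla\phi$ vanishes at $t=\pm\eps$, so it and its first derivatives are at most $C\eps\phi(0)$. Use this to eliminate $\del_t\phi$. Since $\min_qG(p,q)=2\sqrt{1+|p|^2}$, the limit equation is the linearized minimal surface equation. Finally, $\psi=\phi/\sqrt{1+|\nabla_\xi f|^2}$ at $t=0$.
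\end{proof}

\begin{proof}[Proof of Lemma \ref{formal}]
In normal coordinates $\Delta=\del_z^2-H_z\del_z+\Delta_z$, where $H_z$ and $\Delta_z$ belong to the parallel surface. Given $h$ close to $1$ on $\Sigma$, there is a unique polynomial
\[
v=hz+h_2z^2+\dots+h_{k+2}z^{k+2}
\]
such that $\Delta v$ vanishes to order $k+1$ at $z=0$. Here $h_2=Hh/2$. Let $P_h(t)$ be the value of $\log|\nabla v|$ at the point of the normal line where $v=t$. Starting from $h=1$, apply $k$ times the map
\[
h\mapsto h\exp\big(-\tfrac12(P_h(1)+P_h(-1))\big).
\]
With the resulting $h$, set $v_\Sigma=v$ and $\cH[\Sigma]=\frac h2(P_h(1)-P_h(-1))$.

Dilate by $\eps=1/\rho$. Since $P_h(0)=\log h$ and $P_h'(0)=H/h$,
\[
\frac{P_h(\eps)+P_h(-\eps)}2=\log h+\eps^2a,\qquad\frac{P_h(\eps)-P_h(-\eps)}{2\eps}=\frac Hh+\eps^2b,
\]
where $a,b$ are smooth functions of $\eps$ and of finite jets of $\Sigma$ and $h$. The iteration reads $h\mapsto\exp(-\eps^2a)$, so each step gains a factor $\eps^2$ in every $C^j$ norm. This gives (a) and (b).

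In the dilated variables $v_\Sigma=z+\eps^2zq_1+z^2q_2$, with $q_1,q_2$ smooth in $z$ and in the jet at the foot point. Passing to $\Sigma'$ changes that jet by at most $C\eps\|w\|$, and changes $z$ by $-\eps w$ up to $C\eps^3\|w\|^2$. This gives (c).

In (d), the Taylor polynomial of $\tilde u_i$ in $z$ is the polynomial $v$ with $h=|\nabla u_i|$. By Lemma \ref{smooth} and the free boundary condition, $P_h(\pm\eps)$ is of size $\eps^{k+2}$ in every $C^j$ norm. So $h$ agrees to this order with the result of the iteration, and (d) follows.
\end{proof}

\subsection{The tangent cylinder.}\label{sec:cone}

Let $E_\pm$ be the components of $\R^n\setminus\cC$, and put
\[
d=n-2+2\gamma.
\]
Simons' estimate $\mu_1\le-(n-2)$ \cite{Simons} gives $\gamma<-1$. Stability gives $d\ge1$, and strict stability means $d>1$. From now on $\cC$ is strict, and $\kappa$ denotes a small positive number, always less than $(d-1)/2$ and $1/(8(2-\gamma))$. We need three facts.

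\begin{itemize}
\item[(C1)] \cite{HS} Each $E_\pm$ is foliated by the dilates of a smooth minimal hypersurface on which $x\cdot\nu\ne0$. We call these dilates, and $\cC$ itself, \emph{leaves}. Strict minimality says that near infinity they are graphs over $\cC$ of $a\rho^\gamma\varphi_1+O(\rho^{\gamma-\delta})$, with a different $a\in\R$ for each leaf. On a smooth leaf the Jacobi field $|x\cdot\nu|$ is comparable to $\rho^\gamma$.

\item[(C2)] \cite[Theorem 1.1 and Remark 1.2]{ES} A nonempty minimizing boundary lying on one side of $\bC$ is $M\times\R$ for a leaf $M$. The theorem assumes density at infinity less than twice that of $\bC$. This holds here because, by the strong maximum principle, the blow-down is $\bC$ with multiplicity one.

\item[(C3)] \cite{Si21}, \cite[\S2]{ES} Call a Jacobi field on $\bC$ \emph{admissible} if it is locally bounded by $C\rho^{\gamma-\kappa}$. There are Jacobi fields $\Phi_i=\rho^{\gamma_j}\varphi_j\,p_i(\rho^2,y)$, with $p_i$ a polynomial, which are homogeneous of degrees $\lambda_i\in\gamma_j+\mathbb Z_{\ge0}$ and form an orthogonal basis of $L^2(\bC\cap\del B_1)$. The only one of lowest degree is $\Phi_1=\rho^\gamma\varphi_1$. An admissible field $w$ in $B_1$ is a series in the $\Phi_i$, and as a consequence $\sup_{B_{1/2}}\rho^{-\gamma}|w|\le C|w|_{L^2(B_1)}$.
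\end{itemize}

Fix a point $P\in\cL\times\{0\}$.

\begin{lemma}\label{positive}
Let $w$ be a positive Jacobi field on $\bC\cap\{\rho>0\}$.
\begin{enumerate}
\item[(a)] $w(\Lambda P)\le C\Lambda^\gamma w(P)$ for $\Lambda\ge2$, with $C$ depending only on $\cC$. This does not need strictness.
\item[(b)] If $w$ is admissible away from the origin, then $w=(c_1+c_2R^{-d})\Phi_1$ with $c_1,c_2\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\bar w(\rho,y)=\rho^{-\gamma}\int_\cL w\varphi_1$ solves $\bar w_{\rho\rho}+\frac d\rho\bar w_\rho+\bar w_{yy}=0$. So does
\[
h=1-\frac{2y^2}{\Lambda^2}+\frac{2\rho^2}{(d+1)\Lambda^2}.
\]
In the box $\{\rho\le\Lambda,\ |y|\le\Lambda\}$ we have $h\le2$, and $h\le0$ when $|y|=\Lambda$. Let $m$ be the minimum of $\bar w$ on the side $\rho=\Lambda$. The maximum principle gives $\bar w\ge mh/2$. The axis plays no role, because $\log(\Lambda/\rho)$ is a supersolution. Harnack's inequality now gives (a).

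In (b), the coefficient of $w(R\,\cdot)$ along $\Phi_i$ is $a_iR^{\lambda_i}+b_iR^{2-n-\lambda_i}$. The integration by parts is justified because the boundary terms at $\rho=\tau$ have size $\tau^{d-1-\kappa}$. Since $w>0$ and $|\Phi_i|\le C_i\Phi_1$ on the unit sphere, each coefficient is bounded by a multiple of the first. Letting $R\to\infty$ and $R\to0$ shows that all the others vanish.
\end{proof}

\subsection{Tame ends.}

\begin{definition}
A \emph{tame end} is a smooth graph $\Sigma$ over the exterior of a ball, with $\lambda^{-1}\Sigma\to\bC$ as $\lambda\to\infty$, which has the following property. For every divergent sequence $(x_i,y_i)\in\Sigma$, a subsequence of $|x_i|^{-1}(\Sigma-y_ie)$ converges to $M\times\R$ for a leaf $M$, smoothly and with multiplicity one away from the axis.
\end{definition}

By an \emph{exact graph} we mean an entire minimal graph (of \emph{type} $H$) or the zero set of a graphical solution (of \emph{type} $\cH$), with tangent cylinder $\bC$. Its blow-down is unique, by Proposition \ref{unique} in the appendix. We name the sides so that $E_+\times\R$ is the limit of the region above the graph.

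\begin{lemma}\label{tame}
Let $u$ be a global minimizer, nondecreasing in $y$, whose only blow-down is $E_+\times\R$. If $\lambda_i\to\infty$ and $y_i\in\R$, then every nonempty limit of $\lambda_i^{-1}(\{u=0\}-y_ie)$ is $M\times\R$ for a leaf $M$. The same holds for monotone minimizing boundaries. In particular, an exact graph $\Sigma$ of type $\cM\in\{H,\cH\}$ is tame, and $\cM[\Sigma]=O(\rho^{-k})$.
\end{lemma}

\begin{proof}
If $y_i/\lambda_i$ is bounded, the limit is $\bC$. Otherwise we may suppose $y_i/\lambda_i\to+\infty$. For compact $K\subset E_+$ and large $i$ we have $u=1$ on $\lambda_iK\times\{0\}$, hence on $\lambda_iK\times[0,\infty)$. So the limit lies on one side of $\bC$, and (C2) applies. The last assertion follows from Lemmas \ref{smooth} and \ref{formal}(d).
\end{proof}

On a tame end choose points $P_r$ with $P_r/r\to P$. By tameness, every point can be joined to one where $\rho$ is twice as large, by a path of bounded length in the metric $\rho^{-1}ds$. Repeat this until $\rho$ is comparable to $R$. Since $\cL$ is connected, we find that
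\begin{equation}\label{chain}
X\text{ and }P_{R(X)}\text{ are at distance at most }C\log(2R/\rho)\text{ in the metric }\rho^{-1}ds.
\end{equation}

Let $\Sigma_w$ denote the normal graph of $w$ over a tame end $\Sigma$, and let $\cM\in\{H,\cH\}$. If $w,w'=O(1)$, Lemma \ref{formal}(a) gives
\begin{equation}\label{lin}
\big|\cM[\Sigma_{w'}]-\cM[\Sigma_w]-J(w'-w)\big|\le C\rho^{-3}\|w'-w\|,
\end{equation}
and likewise for derivatives.

Let $\del_e$ be differentiation along the tangential part $e^\top$ of $e$. By translation invariance, the linearization of $\cM$ sends $\psi$ to $-\del_e\cM$. Apply this on $\Sigma$ and on $\Sigma_w$, and subtract. For $g=\psi_{\Sigma_w}-\psi_\Sigma$ we get
\begin{equation}\label{geq}
\rho^2|Jg|\le C\rho^{-1}\big(\|g\|+\|w\|\,\|\psi\|\big)+\rho^2|\del_e\cM[\Sigma]|+\rho^2|\del_e\cM[\Sigma_w]|.
\end{equation}
The same identity gives $|\del_e(\cH-H)[\Sigma]|\le C\rho^{-4}\|\psi\|$. Finally, the normal of $\Sigma_w$ is parallel to $\nu-(1-wA)^{-1}\nabla w$, and $Ae^\top=-\nabla\psi$. Hence
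\begin{equation}\label{gw}
|\del_ew+g|\le C\rho^{-2}\|w\|^2\big(|g|+\|\psi\|\big).
\end{equation}

\section{The Jacobi operator on a tame end.}\label{sec:jacobi}

\subsection{Super and subsolutions in the necks.}\label{sec:super}

\begin{lemma}[cf. \S3 in \cite{ES}]\label{weights}
For $a=\gamma\pm\kappa$ there is a smooth positive function $W_a$ on $\R^n\setminus\{0\}$, homogeneous of degree $a$, with $\pm JW_a\ge c\rho^{a-2}$ on every leaf. The same inequality, with a smaller $c$, holds near infinity on every tame end.
\end{lemma}

\begin{proof}
Extend $\varphi_1$ to a smooth positive function of degree zero. Then $\rho^a\varphi_1$ satisfies the inequality on $\cC$, hence near infinity on a fixed smooth leaf. On this leaf put $\zeta=|x\cdot\nu|$ and $v=\rho^a\varphi_1/\zeta$. For any smooth $h$,
\[
J(\zeta h(v))=h'(v)J(\zeta v)+\zeta h''(v)|\nabla v|^2.
\]
Let $a<\gamma$, so that $v\to0$ at infinity. Take $v_0$ small. Choose $h$ concave, equal to the identity near $0$, with $h'>0$ below $v_0$ and $h'=0$ above $v_0$. Then $J(\zeta h(v))\le0$, strictly outside the compact set $\{v\ge v_0\}$. Add a small multiple of a compactly supported function $b$ with $Jb<0$ on that set; such a $b$ is obtained by solving a Dirichlet problem and cutting off. For $a>\gamma$ use instead a convex $h$, constant below a large $v_0$ and equal to the identity near infinity.

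Do this on one leaf on each side, and extend by homogeneity. The extension equals $\rho^a\varphi_1$ near $\cC$, so it is smooth. The last assertion follows from tameness.
\end{proof}

\begin{lemma}\label{neck}
Let $\Sigma$ be a tame end, $r_i\to\infty$ and $s=\rho/r_i$. Let $w_i$ be smooth functions on $\Sigma\cap\{r_i/4\le R\le4r_i\}$. The conclusions below hold for large $i$ on $\{r_i/2\le R\le2r_i\}$.
\begin{enumerate}
\item[(a)] If $|w_i|\le Cs^{-m}$ for some $m>0$, and $\rho^2|Jw_i|\le o(1)w_i^*+Cs^{\gamma-\kappa}$, then $|w_i|\le C's^{\gamma-\kappa}$.
\item[(b)] Suppose $|w_i|\le Cs^{\gamma-\kappa}$ and $\rho^2|Jw_i|\le o(1)(|w_i|+s^{\gamma+\kappa})$. Suppose also that $w_i(r_i\cdot)$ converges locally uniformly off the axis to a function $\ge c\rho^\gamma$. Then $w_i\ge c's^{\gamma+\kappa}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use units in which $r_i=1$, and write $W=W_{\gamma-\kappa}$.

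(a) Let $\zeta(R)$ be a Lipschitz cutoff, equal to $1$ on $[1/2,2]$ and supported in $[1/3,3]$. Suppose that the maximum of $\zeta^m|w_i|/W$, attained at $X_i$, tends to infinity. This quotient is at most $C(\zeta/\rho)^m$, so $\rho/\zeta\to0$ at $X_i$. Hence $\zeta$ is asymptotically constant at the scale $\rho(X_i)$. Rescale as in the definition of tameness and divide by $w_i(X_i)$. By $W^{2,p}$ estimates, a subsequence converges to a Jacobi field on some $M\times\R$ that touches a positive multiple of $W$ from below. This contradicts $JW<0$.

(b) Only points near the axis matter. Write the hypothesis as $(J+q_i)w_i=f_i$, with $\rho^2|q_i|\le o(1)$ and $|f_i|\le o(1)\rho^{\gamma+\kappa-2}$. For $1/3\le|y_0|\le2$ consider
\[
B=W_{\gamma+\kappa}-K(y-y_0)^2W\qquad\text{on }\{\rho\le\tau,\ |y-y_0|\le1/20\}.
\]
For large $K$ we have $B\le w_i$ at the two ends. Lemma \ref{weights} and Young's inequality give
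\[
(J+q_i)B\ge c\rho^{\gamma+\kappa-2}-CK\rho^{\gamma-\kappa}.
\]
For small $\tau$ and large $i$ this exceeds $f_i$, and also $B\le C\tau^{\gamma+\kappa}\le w_i$ on $\rho=\tau$. The operator $J+q_i$ has the positive supersolution $W$, so the maximum principle gives $w_i\ge B$. Now set $y=y_0$.
\end{proof}

\subsection{The slope of an exact graph.}

\begin{prop}\label{slope}
On an exact graph $\Sigma=\{y=F(x)\}$,
\begin{equation}\label{psi}
\rho^{\gamma-\eta}\le\psi\le\rho^{\gamma+\eta},\qquad R\le\rho^{1-\gamma+\eta}.
\end{equation}
\end{prop}

\begin{proof}
By Lemmas \ref{smooth} and \ref{tame}, we have $\psi\to0$, $|\nabla\psi|\le C\psi/\rho$ and $\rho^2|J\psi|=o(\psi)$. By \eqref{chain}, Lemma \ref{neck}(a) applies to $\psi/\psi(P_r)$ as $r\to\infty$. So every limit of $\psi(r\cdot)/\psi(P_r)$ has the form in Lemma \ref{positive}(b), and Lemma \ref{neck}(b) applies too. With $m(r)=r^{-\gamma}\psi(P_r)$ we get, for every small $\kappa$,
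\begin{equation}\label{psim}
c\,(\rho/R)^\kappa\le\frac{\psi}{m(R)\rho^\gamma}\le C(\rho/R)^{-\kappa}.
\end{equation}

Every limit of $m(tr)/m(r)$ is of the form $c_1+c_2t^{-d}$, with $c_1,c_2\ge0$ and $c_1+c_2=1$. Doubling $r$ multiplies $c_2/c_1$ by $2^{-d}$. So the ratios $q_i=m(2^{i+1})/m(2^i)$ approach $[2^{-d},1]$ and satisfy $q_{i+1}=T(q_i)+o(1)$, where $T$ is continuous, fixes the endpoints, and satisfies $T(q)>q$ between them. Hence $q_i\to2^{-d}$ or $q_i\to1$.

Consider a \emph{gradient curve}, that is, a curve $(x(y),y)$ in $\Sigma$ with $x'=\nabla F/|\nabla F|^2$. It is tangent to $e^\top$, and
\begin{equation}\label{curve}
|x'(y)|\le2\psi.
\end{equation}
If $q_i\to2^{-d}$, then \eqref{psim} gives $|(\rho^{1-\gamma+\kappa})'|\le y^{\kappa-d+\eta}$ along the curve. This is integrable, so $x(y)$ stays bounded while $F(x(y))=y\to\infty$. That is impossible, since $F$ is entire.

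Thus $m(r)=r^{o(1)}$, and $R^{-\eta}\rho^\gamma\le\psi\le R^\eta\rho^\gamma$. In particular $|\nabla F|\le\rho^{-\gamma}(\rho+|F|)^\eta$. Integrating along rays gives $R\le\rho^{1-\gamma+\eta}$, and \eqref{psi} follows.
\end{proof}

Let $S=\Sigma\cap\{y=0\}$. From \eqref{psi}, \eqref{curve} and \eqref{interp} we obtain three consequences.
\begin{itemize}
\item[(S1)] If $1\le|t|\le\rho^{1-\gamma-\delta}$, then $\Sigma+te$ is locally the normal graph over $\Sigma$ of a function $O(|t|\rho^{\gamma+\eta})$.
\item[(S2)] For $|y|\le2\rho$, the surface $\Sigma$ is the normal graph over $S\times\R$ of a function $O(\rho^{1+\gamma+\eta})$, which is $O(1)$.
\item[(S3)] Along a fixed gradient curve, $\rho\le y^{1/(1-\gamma)+\eta}$ as $y\to\infty$.
\end{itemize}

\subsection{Inverting the Jacobi operator.}

\begin{lemma}\label{slice}
Let $\beta$ differ from all $\gamma_j$ and all $3-n-\gamma_j$. If $f=O(\rho^{\beta-2})$ on $S$, there is $w=O(\rho^\beta)$ with $J_Sw=f$ near infinity. Moreover $\dim\cK_\lambda=\#\{j:\gamma_j=\lambda\}$.
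\end{lemma}

\begin{proof}
Separation of variables \cite{CHS} gives a right inverse for $J_\cC$ on $\{\rho\ge r_0\}$ in H\"older spaces of weight $\beta$, with norm independent of $r_0$. If $\beta>3-n-\gamma$, one may also impose zero boundary values, and the kernel then has dimension $\#\{j:\gamma_j<\beta\}$. For large $r_0$ the operator $J_S$ is a small perturbation of $J_\cC$, so both statements persist. A solution near infinity can be cut off and then corrected, using a weight just below $\gamma$, to a solution with zero boundary values. So $\dim\cK_\lambda$ is the jump of the kernel dimension at $\beta=\lambda$.
\end{proof}

\begin{lemma}\label{inverse}
Let $\Sigma$ be a tame end. Let $\sigma>0$ be such that $\gamma-\kappa+\sigma$ is not one of the degrees in {\rm(C3)}, and put $Z=\rho^{\gamma-\kappa}R^\sigma$. If $f=O(\rho^{-2}Z)$, there is $w=O(Z)$ with $Jw=f$ near infinity.
\end{lemma}

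\begin{proof}
It suffices to prove the following for large $r_0$. If $f$ is supported in $\{R\ge r_0\}$ and $\rho^2|f|\le Z$, then there is $w\in W^{2,p}_{\rm loc}$ with
\[
|w|\le CZ,\qquad\rho^2|Jw-f|\le Z/2.
\]
One then iterates on the error restricted to $\{R\ge r_0\}$ and applies Schauder estimates.

Split $f$ into pieces supported in dyadic annuli $\{r\le R<2r\}$. Consider one piece, still called $f$, in units where $r=1$. We will choose $\Lambda$ large, then $\tau$ small, then $r_0$ large. Exhaustion with the barrier $W_{\gamma-\kappa}$ gives a solution of $Jv=f$, outside a fixed compact subset of $\Sigma$, with $|v|\le C\rho^{\gamma-\kappa}$. By compactness, $v$ is uniformly close on $B_{1/2}\cap\{\rho\ge\tau\}$ to a Jacobi field $v_0$ on $\bC\cap B_1$ with the same bound.

Let $\Pi$ be the sum of the terms of $v_0$ of degree less than $\gamma-\kappa+\sigma$. By (C3) there is $\theta\in(0,\sigma)$ with
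\[
|v_0-\Pi|\le CR^\theta Z\quad(R\le1/4),\qquad|v|+|\Pi|\le CR^{-\theta}Z\quad(R\ge1).
\]
Transplant $\Pi$ to $\Sigma$ on $\{\rho\ge\tau\}$, and set $\tilde v=v-\chi(\rho/\tau)\Pi$, where $\chi=0$ below $1$ and $\chi=1$ above $2$. On the annulus $\{1/(4\Lambda)\le R\le4\Lambda\}$ we have $|\Pi|\le C_\Lambda\rho^\gamma$. Hence on this annulus
\[
\rho^2|J\tilde v-f|\le(C_\Lambda\tau^\kappa+o(1))Z\le\Lambda^{-\theta}Z.
\]

Moreover $|\tilde v|\le C\Lambda^{-\theta}Z$ where $R$ is comparable to $\Lambda$ or to $1/\Lambda$. This follows from the bounds above, except on the part of the inner region where $\rho\le2\tau$. There Lemma \ref{neck}(a), used with $\kappa/2$, gives $|v|\le C_\Lambda\rho^{\gamma-\kappa/2}$, which suffices for small $\tau$. Interior estimates give the same bound for $\rho|\nabla\tilde v|$.

Multiply $\tilde v$ by a cutoff in $R$, equal to $1$ on $[1/\Lambda,\Lambda]$ and supported in $[1/(2\Lambda),2\Lambda]$. The result solves the equation with error at most $C\Lambda^{-\theta}\rho^{-2}Z$. Each point meets at most $C\log\Lambda$ of these supports. So the sum over all pieces has the required properties when $\Lambda$ is large.
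\end{proof}

\section{Construction of the barriers.}\label{sec:ansatz}

\subsection{The approximate end.}

We call a tame end $U$ an \emph{approximate end of type} $\cM$ if it satisfies \eqref{psi} and $\cM[U]=O(\rho^{\gamma-\kappa-2})$ for some $\kappa$.

\begin{prop}\label{ansatz}
Let $\Sigma$ be an exact graph of type $\cM_0$, and let $\cM\in\{H,\cH\}$. Let $\gamma<\beta<b<0$, with $\beta>-1$ if $\cM\ne\cM_0$. Let $w_0=O(\rho^\beta)$ be a function on $S$ with $J_Sw_0=O(\rho^{\beta-3})$. Then there is an approximate end $U=\Sigma_w$ of type $\cM$ with $w=O(\rho^b)$. If $\cM=\cM_0$, then in addition
\begin{equation}\label{onslice}
w=w_0+O\big(\rho^{b-1}+\rho^{(\gamma+b)/2}\big)\qquad\text{on }S.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: correction on one slice.}
For a function $\phi=O(\rho^\beta)$ on $S$, extend $\phi\nu_S$ constantly along normals and cut it off in a thin conical neighborhood of $S$. This gives a vector field $V=O(\rho^\beta)$ on $\R^n$. Let $\Psi(x,y)=(x+V(x),y)$, and define on $\Sigma$
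\[
\mathcal E(\phi)=\cM[\Psi(\Sigma)]\circ\Psi-\cM_0[\Sigma].
\]
By (S2) and Lemma \ref{formal}(a), on $S$ we have
\[
|\mathcal E(\phi+\phi')-\mathcal E(\phi)-J_S\phi'|\le C\rho^{-3}\|\phi'\|,
\]
and likewise for derivatives. Start from $\phi=w_0$. The error on $S$ is $O(\rho^{-3})$, and it is $O(\rho^{\beta-3})$ if $\cM=\cM_0$. Each use of Lemma \ref{slice} improves it by a factor $\rho^{\eta-1}$. After finitely many steps we have $\phi=O(\rho^\beta)$ with $\mathcal E(\phi)=O(\rho^{-k})$ on $S$. If $\cM=\cM_0$, then $\phi-w_0=O(\rho^{b-1})$.

\emph{Step 2: the error away from the slice.}
We claim that on all of $\Sigma$
\begin{equation}\label{off}
\mathcal E=O(\rho^{\beta+\gamma-3+\eta}R).
\end{equation}
The quantity $\rho^{2-\beta}\mathcal E$ is a smooth function, with uniform bounds, of the horizontal position and of a finite jet of the surface, both measured at scale $\rho$. It has no explicit dependence on $y$. In particular $\mathcal E=O(\rho^{\beta-2})$, which proves \eqref{off} where $|y|\ge\rho^{1-\gamma-\eta}$.

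At any other point $(x,y)\in\Sigma$, the value of $\mathcal E$ is that of the same expression for $\Sigma-ye$ at $(x,0)$. By (S1) and \eqref{curve}, this pointed surface differs from $\Sigma$ at a point of $S$ by at most $R\rho^{\gamma-1+\eta}$, at scale $\rho$. Since $\mathcal E=O(\rho^{-k})$ on $S$, we get \eqref{off}. The derivative bounds come from \eqref{interp}.

\emph{Step 3: correction on the whole end.}
Write $\Psi(\Sigma)=\Sigma_{w_1}$ with $w_1=O(\rho^\beta)$. Choose
\[
\frac{\beta-\gamma}{1-\gamma}<\sigma<\frac{b-\gamma}{1-\gamma}.
\]
Then $0<\sigma<1$. By \eqref{psi} and \eqref{off}, for small $\kappa$,
\[
\cM[\Sigma_{w_1}]=O(\rho^{\gamma-\kappa-2}R^\sigma),\qquad\rho^\gamma R^\sigma\le\rho^b.
\]
Correct $w_1$ repeatedly by Lemma \ref{inverse}, avoiding the exceptional exponents. By \eqref{lin}, each step improves the error by a factor $\rho^{-1}\le R^{-1/(2-\gamma)}$. After finitely many steps we obtain $w=w_1+w_2$ with
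\[
w_2=O(\rho^{\gamma-\kappa}R^\sigma),\qquad\cM[\Sigma_w]=O(\rho^{\gamma-\kappa-2}).
\]
Thus $w=O(\rho^b)$. On $S$ we have $w_1=\phi+O(\rho^{\beta-1})$. Since $\sigma<(b-\gamma)/2$, \eqref{onslice} follows.

\emph{Step 4: the result is a graph.}
Let $U=\Sigma_w$ and $g=\psi_U-\psi_\Sigma$. Since $\Psi$ commutes with vertical translations, it changes $\psi$ only by a factor $1+O(\rho^{\beta-1})$. Hence
\[
|g|\le\rho^{\gamma-1}+C\rho^{\gamma-\kappa-1}R^\sigma\le CR^{\gamma-\kappa}(\rho/R)^{\gamma-\kappa-1}.
\]
By \eqref{geq} and \eqref{interp}, $\rho^2|Jg|\le\rho^{-1/2}g^*+\rho^{\gamma-\kappa}$. Lemma \ref{neck}(a), applied to $r^{\kappa-\gamma}g$, gives $|g|\le C\rho^{\gamma-\kappa}$. So $\psi_U=(1+o(1))\psi_\Sigma>0$.

Consider the map that sends $x$ to the horizontal projection of the point of $U$ over $(x,F(x))$. For large $|x|$ it is an orientation-preserving local diffeomorphism, at bounded distance from the identity. By degree theory, $U$ is a graph near infinity. It inherits tameness and \eqref{psi} from $\Sigma$.
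\end{proof}

\subsection{The free boundary barriers.}

\begin{lemma}\label{barriers}
Let $U$ be an approximate end of type $\cH$. Over $\{\rho\ge\rho_0\}$, with $\rho_0$ large, there are a layer $v$ with zero set $U$, a subsolution $v^+$ and a supersolution $v^-$ such that
\[
v(\cdot-e)\le v^\pm\le v(\cdot+e).
\]
\end{lemma}

\begin{proof}
Let $U^\pm$ be the normal graphs over $U$ of $\pm W_{\gamma-\kappa/2}$. They satisfy \eqref{psi}. By \eqref{lin} and Lemma \ref{weights},
\begin{equation}\label{strictbar}
\pm\cH[U^\pm]\le-c\rho^{\gamma-\kappa/2-2}.
\end{equation}
Set $v=v_U$ and $v^\pm=v_{U^\pm}\pm K\rho^{-k}z^2$, where $z$ is the signed distance to $U^\pm$. For large $K$, Lemma \ref{formal}(b) gives $\pm\Delta v^\pm>0$. Together with \eqref{strictbar}, it also gives the required inequalities for $|\nabla v^\pm|$ at the levels $\pm1$.

Lemma \ref{formal}(c), applied to small vertical translations, shows that all three functions have $y$-derivative at least $\psi-C\|\psi\|/\rho-C\rho^{-k}\ge\rho^{\gamma-\eta}$. It also gives $|v^\pm-v|\le C\rho^{\gamma-\kappa/2}$. Truncating at $\pm1$ and extending by these constants completes the proof.
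\end{proof}

\section{Existence and regularity of the entire solution.}\label{sec:exist}

\begin{prop}\label{fill}
Let $U$ be an approximate end of type $\cM$. There is an exact graph of type $\cM$ which, near infinity, is the normal graph over $U$ of a function $O(\rho^{\gamma+\eta})$.
\end{prop}

We give the proof for $\cM=\cH$ and list the changes for $\cM=H$ at the end.

\subsection{A global minimizer on one side of the end.}

For large $\ell$, let $T_\ell$ bound $|y|$ on the interphases of $v$ and $v^\pm$ over $\{\rho_0\le\rho\le\ell\}$, and put $T=3T_\ell+\ell$. Minimize $I$ in $\{\rho<\ell,\ |y|<T\}$, with boundary values $v$ on the side and $\pm1$ on the top and bottom. By monotone rearrangement, as in \cite[\S5.1]{K}, the minimizer $u_\ell$ can be taken nondecreasing in $y$. Truncating between two horizontal planar solutions does not increase the energy. So we may also assume $u_\ell=\pm1$ for $\pm y\ge T_\ell+2$.

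Let $t_\ell^\pm\in[1,2T_\ell+2]$ be the least numbers such that
\[
v^+(\cdot-t_\ell^+e)\le u_\ell\le v^-(\cdot+t_\ell^-e)\qquad\text{on }\{\rho=\rho_0\}.
\]
By Lemmas \ref{barriers} and \ref{comp}(b), these inequalities hold for $\rho_0\le\rho\le\ell$. Pass to a subsequence and, if necessary, change the signs of $y$ and $u$. We may then assume that either $t_\ell^+=t_\ell^-=1$ for all $\ell$, or $t_\ell^+>1$ for all $\ell$.

Let $u$ be a limit of $u_\ell(\cdot+t_\ell^+e)$. It is a global minimizer, nondecreasing in $y$, and $u\ge v^+$ for $\rho\ge\rho_0$. It is not constant. In the first case this is clear. In the second, minimality of $t_\ell^+$ shows that $u_\ell(\cdot+t_\ell^+e)<1$ at a point with $\rho=\rho_0$ and $y\ge-C$. The same function equals $1$ for $\rho=\rho_0$ and $y\ge C$. So it has a free boundary point in a fixed compact set, and (F1) applies.

Every blow-down of $u$ contains $E_+\times\R$ and has the origin on its boundary. By (C2) it equals $E_+\times\R$. Thus Lemma \ref{tame} applies to $u$.

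\subsection{The minimizer stays close to the end.}

Replace $U$ by $U+2e$, which is harmless by \eqref{psi}. Over $\{\rho\ge\rho_0\}$ the zero set of $u$ now lies weakly below $U-e$. Define on $U$
\[
\dd(X)=\min\{\rho,\ \dist(X,\{u=0\})\}.
\]
Then $\dd\ge\rho^{\gamma-\eta}$. We will show that $\dd\le\rho^{\gamma+\eta}$.

\emph{Harnack inequality.} Let $X_i\in U$ diverge, with $\dd/\rho\to0$ at $X_i$. Rescale as in the definition of tameness. The limits of $U$ and of $\{u=0\}$ are cylinders over leaves with a common point, so they coincide. By Lemma \ref{smooth}, on compact subsets of the regular part $\{u=0\}$ is the normal graph over $U$ of $-w$, where $w=(1+o(1))\dd$. Subtracting the equations of the two surfaces gives
\[
\rho^2|Lw|\le C\rho^{-2}\|w\|+C\rho^{\gamma-\kappa}\le\rho^{-1}w^*+C\rho^{\gamma-\kappa}.
\]
Here $L$ is a linear second order operator whose rescaled coefficients tend to those of $J$. For connected compact sets $K\Subset K'$ in the rescaled picture, Harnack's inequality gives
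\[
\sup_Kw\le C\big(w(X_i)+\rho^{-1}\sup_{K'}w+\rho^{\gamma-\kappa}\big).
\]
Iterate this $k$ times on increasing sets, and use $\rho^{\gamma-\eta}\le w\le\rho$. We get $\sup_Kw\le Cw(X_i)$. Therefore
\begin{equation}\label{dlimit}
\dd/\dd(X_i)\text{ subconverges to a positive Jacobi field.}
\end{equation}
It follows that $\dd^*\le C\dd$ everywhere near infinity, since this is trivial where $\dd/\rho$ is not small.

\emph{Away from the axis.} We have $\dd(P_r)=o(r)$. By \eqref{dlimit} and Lemma \ref{positive}(a), $\dd(P_{\Lambda r})\le C\Lambda^\gamma\dd(P_r)$ for each fixed $\Lambda$ and large $r$, with $C$ independent of $\Lambda$. Hence $\dd(P_r)\le r^{\gamma+\eta}$. By \eqref{chain}, $\dd\le C(R/\rho)^mR^{\gamma+\eta}$ for some $m$.

\emph{In the necks.} Repeat the proof of Lemma \ref{neck}(a) for $w_i=r_i^{-\gamma-\eta}\dd$, with any small $\kappa'$ in place of $\kappa$. Suppose that the maxima considered there diverge, and let $X_i$ be the maximum points. If $\dd/\rho\to0$ at $X_i$, then \eqref{dlimit} gives the same contradiction as before.

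Otherwise, along a subsequence, $\dd/\rho(X_i)$ converges on some $M\times\R$ to a nonzero function bounded by $C\rho^{\gamma-\kappa'}$. The rescaled zero sets then have a nonempty limit, which is $M'\times\R$ for a leaf $M'$ by Lemma \ref{tame}. We have $M'\ne M$, and yet $\dist(\cdot,M')\le C\rho^{\gamma-\kappa'}$ near infinity on $M$. This contradicts (C1).

So $\dd\le C\rho^{\gamma-\kappa'}R^{\kappa'+\eta}$ for all small $\kappa'$ and $\eta$. By \eqref{psi}, $\dd\le\rho^{\gamma+\eta}$.

\subsection{The free boundaries are entire smooth graphs.}

By Lemma \ref{smooth}, near infinity $u=\pm1$ at the points with signed distance $\pm3$ from $U$. Every vertical line with $|x|$ large contains such points, at locally bounded heights. So $\lim_{y\to-\infty}u(x,y)$ is a minimizer that equals $-1$ for large $|x|$. It is identically $-1$, because otherwise its blow-down would have a nonempty boundary contained in the axis. The same reasoning applies as $y\to+\infty$. By (F1), the interphase of $u$ is bounded over each bounded subset of $\R^n$.

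Given $x_0$, choose $y_0$ with $u(x_0,y_0)=0$. Then $|u|<1/2$ on a small horizontal disc about $(x_0,y_0)$. In the cylinder above this disc $1-u$ minimizes the one-phase functional, and in the cylinder below it $1+u$ does. By (F3), $F^\pm(u)$ are smooth entire graphs. Thus $u$ is a graphical solution. Near infinity its zero set lies within distance $3$ of $U$, so it is the normal graph found above.

For $\cM=H$, solve the Dirichlet problem for the minimal surface equation over $\{\rho<\ell\}$ with the boundary values of $U$. Use the graphs $U^\pm$ as barriers; they satisfy \eqref{strictbar} with $H$ in place of $\cH$. The translated epigraphs converge to a monotone minimizing set, to which the argument above applies unchanged. The interior gradient estimate for minimal graphs replaces (F3). This proves Proposition \ref{fill}.\qed

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{ansatz} with $w_0=0$ and $-1<\beta<b=\eta-1$. Take $(\cM_0,\cM)=(H,\cH)$ for part (a), and $(\cM_0,\cM)=(\cH,H)$ for part (b). Then apply Proposition \ref{fill}. Since $\gamma<-1$, the zero set of $u$ is the normal graph over $\Gamma$ of a function $O(\rho^b)$. Lemma \ref{formal}(c) and (d) locate the free boundaries.
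\end{proof}

\section{The solutions that follow a given graph.}\label{sec:unique}

\subsection{Orders of growth.}

\begin{lemma}\label{order}
Let $w$ be a bounded function on an exact graph, with $\rho^2|Jw|\le\rho^{-1/2}(w^*+\rho^\gamma)$. Then either $|w|\le\rho^{\gamma-\delta}$, or there is $\lambda\ge\gamma$ with the following properties.
\begin{enumerate}
\item[(a)] $|w|\le\rho^\gamma R^{\lambda-\gamma+\eta}$.
\item[(b)] For each $\eta$ there are $r_i\to\infty$ and $m_i\ge r_i^{\lambda-\eta}$ such that $w(r_i\cdot)/m_i$ converges to a nonzero Jacobi field on $\bC$, homogeneous of degree $\lambda$.
\item[(c)] If $\lambda=\gamma$, the $r_i$ can be chosen so that one of $\pm w$ is at least $\rho^{\gamma-\eta}$ on all the annuli $\{r_i/2\le R\le2r_i\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that the first alternative fails. For small $\kappa$ put
\[
Q(r)=\sup_{R_0\le R\le r}\rho^{\kappa-\gamma}|w|,\qquad\sigma=\limsup_{r\to\infty}\frac{\log Q(r)}{\log r},\qquad\lambda=\gamma-\kappa+\sigma.
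\]
By \eqref{psi}, $0<\sigma<\infty$. We select P\'olya peaks. Fix a small $\eta<\sigma$. Take $r_i'\to\infty$ at which $r^{\eta-\sigma}Q(r)$ is at least $1$ and at least all its earlier values. Let $r_i$ maximize $r^{-\eta-\sigma}Q(r)$ over $r\ge r_i'$. Then
\begin{equation}\label{peak}
Q(r_i)\ge r_i^{\sigma-\eta},\qquad Q(tr_i)\le Q(r_i)\max(t^{\sigma-\eta},t^{\sigma+\eta}).
\end{equation}

Let $m_i=r_i^{\gamma-\kappa}Q(r_i)$ and $w_i=w/m_i$. Where $R$ is comparable to $r_i$, \eqref{psi} gives $\rho^{-1/2}r_i^{2\kappa}\to0$. So there $|w_i|\le Cs^{\gamma-\kappa}$ and $\rho^2|Jw_i|\le o(1)s^{\gamma+\kappa}$. A subsequence of $w_i(r_i\cdot)$ converges to a Jacobi field bounded by $\rho^{\gamma-\kappa}\max(R^{\sigma-\eta},R^{\sigma+\eta})$. By (C3) it is homogeneous of degree $\lambda$, if $\eta$ is small.

The limit is not zero. Indeed, \eqref{peak} shows that $Q(r_i)$ is attained on $R=r_i$. Lemma \ref{neck}(a), used with $\kappa/2$, shows that it is attained where $\rho\ge cr_i$. In particular $\lambda\ge\gamma$. By unique continuation the limit does not vanish identically on $\{\rho\ge R/2\}$. So $\lambda$ is the growth exponent of $w$ in that region, and does not depend on $\kappa$. This gives (a) and (b).

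If $\lambda=\gamma$, the limit is a nonzero multiple of $\Phi_1$. Lemma \ref{neck}(b) then gives (c), since $\kappa$ is arbitrarily small.
\end{proof}

\subsection{Proof of Theorem \ref{fibre}.}

Let $\Sigma$ and $\Sigma'=\Sigma_w$ be asymptotic exact graphs of the same type, so that $w=O(\rho^{-\delta})$. Put $g=\psi_{\Sigma'}-\psi_\Sigma$. By \eqref{interp}, \eqref{lin} and \eqref{geq},
\begin{equation}\label{pair}
\rho^2|Jw|\le\rho^{-1/2}w^*+\rho^{3-k},\qquad
\rho^2|Jg|\le\rho^{-1/2}g^*+\rho^{\gamma-1+\eta}w^*+\rho^{3-k}.
\end{equation}
So Lemma \ref{order} applies to both functions.

We may work with the slice of $\Sigma$ instead of that of $\Gamma$, and with $w|_S$ instead of $\omega_{u'}-\omega_u$. By (S2), these changes only produce errors of relative size $\rho^{-1}$, which Lemma \ref{slice} absorbs.

\emph{Step 1: the slopes agree.}
We claim that $|g|\le\rho^{\gamma-\delta}$. Suppose not. Since $|g|\le\rho^{\gamma+\eta}$, Lemma \ref{order}(c) applies to $g$. By \eqref{gw}, $\del_ew$ then has a fixed sign and size at least $\rho^{\gamma-\eta}$ on a sequence of annuli. Integrate along a gradient curve from $y=r_i$ to $y=3r_i/2$, using (S3). We find that $w$ changes by at least $r_i^{1/(1-\gamma)-C\eta}$. This contradicts the boundedness of $w$.

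\emph{Step 2: if $|w|\le\rho^{\gamma+\eta}$, then $u'$ is a vertical translate of $u$.}
For $t\in\R$ write $\Sigma'+te=\Sigma_{w_t}$ and $u_t'=u'(\cdot-te)$. Then $|w_t|\le\rho^{\gamma+\eta}$, and Lemma \ref{order} applies to $w_t$.

Suppose $w_t\ge\rho^{\gamma-\eta}$ on a sequence of annuli. By Lemma \ref{formal}(c) and (d), on the spheres $\del B_{r_i}$ every level set of $u$ lies strictly below the corresponding one of $u_t'$. Lemma \ref{comp}(c) gives $u_t'\le u$ everywhere. In the same way, the opposite sign gives $u_t'\ge u$.

In the remaining case $|w_t|\le\rho^{\gamma-\delta}$. Then \eqref{psi} gives $\pm w_{t\pm\tau}\ge\rho^{\gamma-\eta}$ for every $\tau>0$. Letting $\tau\to0$ we get $u_t'=u$.

So the closed sets $\{t:u_t'\le u\}$ and $\{t:u_t'\ge u\}$ cover $\R$, and neither is all of $\R$. Hence they intersect. For minimal graphs, the usual comparison principle replaces Lemma \ref{comp}(c).

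\emph{Step 3: the leading term.}
If Step 2 does not apply, Lemma \ref{order} gives an exponent $\lambda\in(\gamma,0)$ for $w$. We claim that
\begin{equation}\label{gain}
|g|\le\rho^{\lambda-1-\delta}\qquad\text{on }\{\rho\ge R/2\}.
\end{equation}
If $\lambda\ge\gamma+1$, this is Step 1. Otherwise take $\kappa$ small, and put
\[
\sigma=\lambda-\gamma-1+\kappa/2\in(-1,0),\qquad Z=R^\sigma W_{\gamma-\kappa}.
\]
On $\bC$,
\[
JZ=\big(-\kappa(d-1-\kappa)\rho^{-2}+\sigma(\sigma+d-2\kappa)R^{-2}\big)Z\le-c\rho^{-2}Z.
\]
Where $\rho/R\to0$, the factor $R^\sigma$ is asymptotically constant at scale $\rho$. So by tameness and Lemma \ref{weights}, $JZ\le-c\rho^{-2}Z$ on $\Sigma$ as well.

By Lemma \ref{order}(a) and \eqref{psi}, the source term for $g$ in \eqref{pair} is at most
\[
\rho^{\gamma-\kappa}R^{\lambda-\gamma-1+\kappa/(1-\gamma)+\eta}\le CZ,
\]
because $1-\gamma>2$. By Step 1, $|g|/(Z+\tau W_{\gamma-\kappa})$ tends to zero at infinity for each $\tau>0$. At a maximum point outside a fixed compact set, \eqref{pair} bounds this quotient independently of $\tau$. Hence $|g|\le CZ$, which proves \eqref{gain}.

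By \eqref{gw} and \eqref{gain}, $\del_ew=O(\rho^{\lambda-1-\delta})$ near $S$. So the limit in Lemma \ref{order}(b) does not depend on $y$. It is therefore $\rho^\lambda\varphi$ for an eigenfunction $\varphi$. Thus $\lambda\in\{\gamma_2,\dots,\gamma_N\}$, and $w|_S$ is not $O(\rho^{\lambda-\delta})$ for any $\delta>0$. By (S2) and \eqref{pair},
\[
J_S(w|_S)=Jw-\del_e^2w+O(\rho^{\lambda-3+\eta})=O(\rho^{\lambda-2-\delta}).
\]
Lemma \ref{slice} now gives $w|_S=w_0+O(\rho^{\lambda-\delta})$ with $w_0\in\cK_\lambda$ nonzero. This proves (a).

\emph{Step 4: every leading term occurs.}
Given $w_0\in\cK_\lambda$, apply Proposition \ref{ansatz} with $\cM=\cM_0$ and $\lambda<\beta<b<0$. Take $b$ so close to $\lambda$ that $b-1<\lambda$ and $(\gamma+b)/2<\lambda$. Then apply Proposition \ref{fill}. By \eqref{onslice}, the resulting graph satisfies \eqref{lead}. This proves (b).

Finally, go through the distinct values $\lambda$ among $\gamma_2,\dots,\gamma_N$ in decreasing order. Consider a maximal class of solutions whose functions $\omega_u$ differ by $O(\rho^{\lambda+\eta})$, and fix one member. Taking the term of order $\lambda$ in \eqref{lead} maps the class onto $\cK_\lambda$, by (b). By (a), the fibres are the classes for the next exponent. At the last stage they are the orbits under vertical translation. This is the stated parametrization.\qed

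\appendix
\section{Uniqueness of the tangent cylinder.}

\begin{prop}\label{unique}
Let $\Sigma$ be an entire minimal graph or the zero set of a graphical solution. Suppose it has a tangent cylinder $\bC=\cC\times\R$ with $\cC$ regular, not necessarily strict. Then $\lambda^{-1}\Sigma\to\bC$ as $\lambda\to\infty$.
\end{prop}

\begin{proof}
We apply Simon's method \cite{Si83,Si89} to the slice $S$. Let $t=\log\lambda$ and
\[
\Theta(t)=\sup_{B_1}|\dist(\cdot,\lambda^{-1}\Sigma)-\dist(\cdot,\bC)|.
\]
Suppose the claim fails. Then for each small $\eps$ there are intervals $[a_i,b_i]$, with $a_i\to\infty$, on which $\Theta\le\eps$, and such that $\Theta(a_i)\to0$ and $\Theta(b_i)=\eps$.

By (F4), every blow-down along $t_i\in[a_i,b_i]$ is a cylinder over a minimizing cone near $\cC$. By Allard's theorem the link of that cone is smoothly close to $\cL$. So for $t\in[a_i-2,b_i+2]$, the set $\lambda^{-1}(S\cap\del B_\lambda)$ is the normal graph over $\cL$, in the sphere, of a small function $h(t)$. All derivatives of $h$ are bounded. Moreover $\del_th$, and $\psi$ on this part of $S$, tend to zero uniformly as $i\to\infty$.

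Fix $\Lambda$ so that the factor $C\Lambda^\gamma$ in Lemma \ref{positive}(a) is at most $1/4$. By Lemma \ref{smooth} and compactness, if $\eps$ is small, then $\psi$ at the point of $S$ over $P$ is at least halved when $t$ increases by $\log\Lambda$. Since $Ae^\top=-\nabla\psi$, we have $|H_S|\le C(\rho^{-3}+\psi/\rho)$. Therefore
\[
\rho|H_S|\le\vartheta(t):=\eps_i\exp(-c(t-a_i)),\qquad\eps_i\to0.
\]

Put $A(t)=\lambda^{2-n}\int_{S\cap\del B_\lambda}|\nabla_S\rho|-|\cL|$. The first variation formula for the field $x/\rho^{n-1}$ gives
\[
c|\del_th|_{L^2}^2-C\vartheta\le A'\le C|\del_th|_{L^2}^2+C\vartheta.
\]
For large $K$ the function $A-K\vartheta$ is increasing. Let
\[
B(t)=\int_{t-1}^{t+1}(A-K\vartheta),\qquad D(t)^2=\int_{t-1}^{t+1}|\del_th|_{L^2}^2.
\]
Then $B'\ge c(D^2+\vartheta)$, $|B|\le2|A|+CB'$, and $B'\to0$ uniformly.

Let $a(t)$ be the area of the graph of $h(t)$, minus $|\cL|$. The mean curvature of this graph in the sphere is at most $C(|\del_th|_{C^1}+\vartheta)$, where the norm includes $t$-derivatives. The \L ojasiewicz--Simon inequality \cite{Si83} and interpolation give, for some $\theta\in(0,1/2)$,
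\[
|a|^{1-\theta}\le C(D^{1-\theta/2}+\vartheta),\qquad|A-a|\le C|\del_th|_{L^\infty}^2\le CD^{2-\theta}.
\]
Hence $|B|^p\le CB'$, with $p=(4-4\theta)/(2-\theta)<2$. As $B$ is increasing,
\[
\int_{a_i}^{b_i}D\le C\int_{a_i}^{b_i}\sqrt{B'}\le C\int_{a_i}^{b_i}B'|B|^{-p/2}\le C\sup|B|^{1-p/2}\to0.
\]
So $h(b_i)-h(a_i)\to0$ in $L^2$, and the blow-down along $b_i$ is $\bC$. This contradicts $\Theta(b_i)=\eps$.
\end{proof}

\end{document}
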